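\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\title{Resonance sets of Anosov systems and the global trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Ruelle resonances of a smooth volume preserving Anosov diffeomorphism of $\T^4$ can contain any subset of the punctured unit disc that accumulates only at the origin. We also disprove the global trace formula conjectured by Dyatlov and Zworski for $C^\infty$ Anosov flows. Its error can be prescribed, it fails for generic time changes, and the regularity exponent in J\'ez\'equel's positive result is optimal.
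\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a $C^\infty$ Anosov diffeomorphism of a closed connected manifold. Its \emph{flat traces} and its \emph{dynamical determinant} are
\begin{gather*}
\tau_p(F)=\sum_{F^px=x}\frac{1}{|\det(I-DF^p(x))|},\qquad d_F(z)=\exp\Big(-\sum_{p\ge1}\frac{\tau_p(F)}{p}z^p\Big).
\end{gather*}
The function $d_F$ extends to an entire function. The reciprocals of its zeros are the \emph{Ruelle resonances} of $F$, that is, the eigenvalues of $u\mapsto u\circ F$ on anisotropic spaces, see \cite{Kitaev,BT}. They form a multiset $\Res(F)$. If $F$ preserves a smooth volume, then $1$ is a simple resonance and all the others lie in the open unit disc \cite{GL}. For a linear automorphism of a torus $\tau_p=1$, so $d_F(z)=1-z$ and $\Res(F)=\{1\}$.

For a $C^\infty$ Anosov flow with generator $X$ one puts, for large $\Re s$,
\begin{gather}\label{eq: D}
D_X(s)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\#}{T_\gamma}\,\frac{e^{-sT_\gamma}}{|\det(I-P_\gamma)|}\Big).
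\end{gather}
Here $\gamma$ runs over the closed orbits, $T_\gamma$ is the period, $T^\#_\gamma$ is the primitive period and $P_\gamma$ is the linearized Poincar\'e map. This function is also entire, and its zeros form the multiset $\Res(X)$ of resonances of the flow, see \cite{GLP,DZ,DG}. Dyatlov and Zworski \cite{DZ} proposed the \emph{global trace formula}
\begin{gather}\label{eq: TF}
\sum_{s\in\Res(X)}e^{st}=\sum_\gamma\frac{T_\gamma^\#\,\delta(t-T_\gamma)}{|\det(I-P_\gamma)|},\qquad t>0,
\end{gather}
which is known as their conjecture, see \cite{J2}. We say that \eqref{eq: TF} holds if, after pairing with any $\varphi\in C_c^\infty(0,\infty)$, the series on the left converges absolutely and the two sides agree. For the suspension of $F$ with roof $1$ we have $D_X(s)=d_F(e^{-s})$. Its resonances are $\log\lambda+2\pi i k$ with $\lambda\in\Res(F)$, $k\in\Z$, and the right-hand side of \eqref{eq: TF} equals $\sum_p\tau_p(F)\delta(t-p)$.
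\medskip

Jin and Zworski \cite{JZ} proved a local version of \eqref{eq: TF}, with the resonances in a strip and a remainder, for all smooth Anosov flows. The global formula is known under additional regularity. For $\upsilon>1$ let $\U^\upsilon$ be the class of smooth maps whose derivatives of order $r\ge1$ are bounded by $\exp(Cr^\upsilon)$ with some constant $C$. It contains all Gevrey classes. J\'ez\'equel \cite{J2} proved \eqref{eq: TF} for flows of class $\U^\upsilon$ with $\upsilon<2$. In \cite{J1} he showed that the discrete time analogue of \eqref{eq: TF} can fail, and that resonances can be very numerous, for transfer operators with a smooth weight on a Smale horseshoe. Those systems are not Anosov and their flexibility comes from the weight, while \eqref{eq: TF} contains no weight. We are not aware of an earlier counterexample among Anosov flows.
\medskip

A related problem is to describe the possible sets of resonances. For a multiset $\Lambda$ in the unit disc, consider the counting function
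\begin{gather*}
n_\Lambda(t)=\#\{\lambda\in\Lambda\colon|\lambda|\ge e^{-t}\}.
\end{gather*}
If $F$ is real-analytic and the dimension is $d$, then $n_{\Res(F)}(t)=O(t^d)$, see \cite{J3}. Nontrivial resonances appear for generic analytic perturbations of linear maps of $\T^2$ \cite{Adam}, and they are known explicitly for maps built from Blaschke products \cite{SBJ,PS}. For Schr\"odinger operators on the half-line, Belov and Gubkin \cite{BG} placed prescribed infinite sets among the resonances by solving an interpolation problem with exponentially small data. We ask their question for Anosov maps. We determine which sets can be contained in $\Res(F)$, and we settle the conjecture.

\begin{Thm}\label{thm: sets}
Let $\Lambda\subset\{0<|\lambda|<1\}$ be a multiset with $n_\Lambda(t)<\infty$ for all $t$. Then $\Lambda\subset\Res(F)$ for some volume preserving $C^\infty$ Anosov diffeomorphism $F$ of $\T^4$.
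\end{Thm}

\begin{Thm}\label{thm: error}
Let $\{e_p\}_{p\ge1}$ be real numbers with $|e_p|^{1/p}\to0$. There is a volume preserving $C^\infty$ Anosov diffeomorphism $F$ of $\T^4$ such that $n_{\Res(F)}(t)=O(t^4)$ and
\begin{gather}\label{eq: error}
\tau_p(F)-\sum_{\lambda\in\Res(F)}\lambda^p=e_p,\qquad p\ge1.
\end{gather}
For the suspension of $F$, the left-hand side of \eqref{eq: TF} converges absolutely on every test function, and the right-hand side exceeds it by $\sum_pe_p\delta(t-p)$.
\end{Thm}

Thus \eqref{eq: TF} cannot be saved by a choice of the order of summation, by a restriction to large $t$, or by a polynomial bound on the number of resonances. The next two theorems show that the assumption $\upsilon<2$ in \cite{J2} is sharp and that the failure is typical.

\begin{Thm}\label{thm: ultra}
Let $\upsilon>1$. If the multiset in Theorem \ref{thm: sets} satisfies $n_\Lambda(t)\le\exp(Ct^{\upsilon-1})$ for $t\ge1$, then $F$ and $F^{-1}$ can be taken in $\U^\upsilon$. In particular, \eqref{eq: TF} fails for some Anosov flow of class $\U^2$.
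\end{Thm}

\begin{Thm}\label{thm: generic}
Let $X$ generate a transitive $C^\infty$ Anosov flow on a closed manifold $\mathcal M$. For all $\phi$ in a residual subset of $C^\infty(\mathcal M,\R)$, formula \eqref{eq: TF} fails for the Anosov flow generated by $e^{-\phi}X$.
\end{Thm}

We add some comments on these statements.
\begin{itemize}
\item The assumption of Theorem \ref{thm: sets} holds for every submultiset of $\Res(F)\setminus\{1\}$, so it is necessary. The same is true of the assumption on $e_p$ in Theorem \ref{thm: error}: if $\sum|\lambda|<\infty$, then $d_F(z)/\prod(1-\lambda z)$ has an entire logarithm, which equals $-\sum e_pz^p/p$.
\item Theorem \ref{thm: generic} gives volume preserving counterexamples in dimension $3$, arbitrarily close to the geodesic flow of a hyperbolic surface. We do not decide whether \eqref{eq: TF} can fail for a geodesic flow itself, nor whether Theorem \ref{thm: sets} holds on $\T^2$.
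\end{itemize}

\section{Realization of dynamical determinants}\label{section: realization}
In \cite{BG} the passage from entire functions to operators is provided by inverse scattering theory. In this section we construct a substitute for it. Three ingredients come from earlier work: fibre maps of the type introduced in \cite{SBJ}, the linear code of \cite{PV}, and the idea from \cite{J1} to store an entire function in a smooth weight on a horseshoe. We combine them so that the weight becomes a part of an Anosov map. We write $\T=\R/\Z$ and $H^*(z)=\overline{H(\bar z)}$.

\subsection{A skew product}
Fix $1<q\le q_0=(3+\sqrt5)/2$, put $K=q+q^{-1}-2\in(0,1]$, and fix $b$ with $(q+1)^{-1}<b<1/2$. Let $\eta\ge0$ be a $1$-periodic Gevrey function with mean $1$ that vanishes on $[-b,b]$. Define $h$ by $h(0)=0$ and $h'=K+(1-K)\eta$. Then $h(x+1)=h(x)+1$, $h'\ge K$, and $h(x)=Kx$ on $[-b,b]$. The base map is
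\begin{gather*}
f(x_0,x_1)=(x_1,\;2x_1+h(x_1)-x_0),\qquad (x_0,x_1)\in\T^2 .
\end{gather*}
For $q=q_0$ it is linear. For $a\in\Cm$, $|a|<1$, let
\begin{gather*}
B_a(w)=\frac{w+a}{1+\bar aw},\qquad \beta_a(y)=y+\frac1\pi\arg(1+ae^{-2\pi iy}).
\end{gather*}
Then $B_a(e^{2\pi iy})=e^{2\pi i\beta_a(y)}$ and $\beta_a'(y)=(1-|a|^2)/|e^{2\pi iy}+a|^2>0$. The fibre maps are
\begin{gather*}
G_a(y_0,y_1)=(y_1,\;2y_1+\beta_a(y_1)-y_0),\qquad (y_0,y_1)\in\T^2 .
\end{gather*}
Given a smooth $\mu\colon\T^2\to\Cm$ with $|\mu|<1$, we set
\begin{gather*}
F_\mu(x,y)=\big(f(x),\,G_{\mu(x)}(y)\big),\qquad (x,y)\in\T^2\times\T^2 .
\end{gather*}

\begin{Lem}\label{lem: Anosov}
The maps $f$ and $F_\mu$ are volume preserving Anosov diffeomorphisms.
\end{Lem}
\begin{proof}
Both maps are inverted by solving for $x_0$ and then for $y_0$. The matrix $DF_\mu$ is block triangular, with diagonal blocks of the form
\begin{gather*}
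A_v=\begin{pmatrix}0&1\\-1&2+v\end{pmatrix},
\end{gather*}
where $v$ stays in a compact subset of $(0,\infty)$. Hence $\det DF_\mu=1$. By a theorem of Lewowicz \cite{Lew}, a diffeomorphism is Anosov if some continuous nondegenerate quadratic form on the tangent bundle strictly increases under its differential on nonzero vectors. For $E(u)=u_1^2-u_0^2$ and $c=2+v$ the form
\begin{gather*}
E(A_vu)-E(u)=2u_0^2-2cu_0u_1+(c^2-2)u_1^2
\end{gather*}
is positive definite, since its determinant is $c^2-4>0$. This settles the case of $f$. For $F_\mu$ take $E(u)+\eps E(u')$, where $u$ and $u'$ are the base and fibre components. Its increment is at least $c_1|u|^2+\eps(c_1|u'|^2-C|u||u'|-C|u|^2)$ with $c_1>0$, which is positive definite for small $\eps$.
\end{proof}

\begin{Lem}\label{lem: fibre}
Let $G=G_{a_p}\circ\dots\circ G_{a_1}$ and $\alpha=a_1\cdots a_p$. Then
\begin{gather*}
\sum_{Gy=y}\frac1{|\det(I-DG(y))|}=1+\sum_{n\ge1}(\alpha^n+\bar\alpha^n).
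\end{gather*}
\end{Lem}
\begin{proof}
Fixed points of $G$ correspond to the zeros of the map $\Phi\colon\T^p\to\T^p$,
\begin{gather*}
\Phi(y)_l=2y_l+\beta_{a_l}(y_l)-y_{l-1}-y_{l+1},\qquad l\in\Z/p\Z .
\end{gather*}
The matrix $D\Phi$ is the periodic discrete Laplacian plus the diagonal matrix with entries $v_l=\beta'_{a_l}(y_l)$, so it is positive definite. Hill's formula states that
\begin{gather*}
\det D\Phi=\tr(A_{v_p}\cdots A_{v_1})-2 .
\end{gather*}
Indeed, after the substitution $v_l\mapsto v_l+\zeta$ both sides are monic polynomials in $\zeta$ of degree $p$. They vanish exactly when the corresponding recurrence has a nonzero $p$-periodic solution, and the zeros of the left one are simple for an open set of $v$. At a fixed point we therefore have $\det D\Phi=|\det(I-DG)|$.

Thus $\Phi$ is a finite covering, and the sum in the lemma is the value at $0$ of the smooth density of $\Phi_*(dy)$. This value is the sum of the Fourier coefficients
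\begin{gather*}
\int_{\T^p}e^{2\pi i\,k\cdot\Phi(y)}dy=\prod_l\int_\T w^{2k_l-k_{l-1}-k_{l+1}}B_{a_l}(w)^{k_l}\,dy,\qquad w=e^{2\pi iy},\quad k\in\Z^p .
\end{gather*}
The function $B_a^{k_l}$ extends holomorphically to the disc if $k_l\ge0$, and antiholomorphically if $k_l\le0$. So the product vanishes unless $k_l(2k_l-k_{l-1}-k_{l+1})\le0$ for all $l$. The sum of these expressions is $\sum(k_l-k_{l+1})^2$, hence only constant vectors $k=(n,\dots,n)$ contribute. They give $1$ for $n=0$, $\alpha^n$ for $n>0$, and $\bar\alpha^{|n|}$ for $n<0$.
\end{proof}

\subsection{A horseshoe in the base}
For $N\ge3$ let $\Sigma$ be the set of sequences $\sigma\in\{-1,0,1\}^\Z$ whose nonzero entries are at distance at least $N$ from each other. Let $S$ be the shift, $(S\sigma)_i=\sigma_{i+1}$.

\begin{Lem}\label{lem: horseshoe}
There are $N\ge3$, $\delta>0$, $L>1$ and a map $\iota\colon\Sigma\to\T^2$ with the following properties.
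\begin{enumerate}
\item[(a)] $\iota\circ S=f\circ\iota$, and $Df=A_K$ on $\Omega=\iota(\Sigma)$.
\item[(b)] If $k\ge1$ and $\dist(\iota\sigma,\iota\sigma')<\delta L^{-k}$, then $\sigma_i=\sigma_i'$ for $|i|\le k$.
\item[(c)] An orbit of $f$ that stays at distance less than $\delta$ from $\Omega$ lies in $\Omega$.
\end{enumerate}
\end{Lem}
\begin{proof}
Put $\xi_i=q^i/(q+1)$ for $i\le0$ and $\xi_i=-q^{1-i}/(q+1)$ for $i\ge1$. The sequence $x_i(\sigma)=\sum_j\sigma_j\xi_{i-j}$ satisfies
\begin{gather}\label{eq: code}
(K+2)x_i-x_{i-1}-x_{i+1}=\sigma_i-\sigma_{i-1}.
\end{gather}
We have $|x_i(\sigma)|\le(q+1)^{-1}+O(q^{-N/2})$. So we can fix $N$ and $0<\delta_0<(K+4)^{-1}$ such that $|x_i(\sigma)|<b-\delta_0$ for all $i$ and $\sigma$. Then $\iota\sigma=(x_{-1}(\sigma),x_0(\sigma))$ satisfies (a). Let $L>1$ be a Lipschitz constant for $f$ and $f^{-1}$, and put $\delta=\delta_0L^{-N-1}$.

Suppose that $\dist(x,\iota\sigma)<\delta_0L^{-k-1}$, and write $f^i(x)=(x_{i-1},x_i)$. For $|i|\le k+1$ the point $x_i$ has a representative in $(-b,b)$ within $\delta_0$ of $x_i(\sigma)$. For these representatives and $|i|\le k$, the left-hand side of \eqref{eq: code} is an integer that differs from $\sigma_i-\sigma_{i-1}$ by less than $1$. Hence \eqref{eq: code} holds for $|i|\le k$.

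Any two elements of $\Sigma$ have a common zero among any three consecutive positions. So the differences $\sigma_i-\sigma_{i-1}$ on an interval of at least three positions determine $\sigma$ on that interval. This proves (b). For an orbit as in (c), the previous paragraph with $k=N$ gives, for each $j$, an element of $\Sigma$ that satisfies \eqref{eq: code} for $|i-j|\le N$. The elements for $j$ and $j+1$ agree where these intervals overlap, so they glue to one $\sigma\in\Sigma$. Then $x_i-x_i(\sigma)$ is a bounded solution of the homogeneous recurrence, and it must vanish.
\end{proof}

\subsection{The determinant}
For a bounded function $m\colon\Sigma\to\Cm$, $n\ge1$ and small $|w|$ we define
\begin{gather*}
Z_n(w)=\exp\Big(-\sum_{p\ge1}\frac{w^p}p\sum_{S^p\sigma=\sigma}\big(m(\sigma)m(S\sigma)\cdots m(S^{p-1}\sigma)\big)^n\Big).
\end{gather*}

\begin{Thm}\label{thm: realization}
Let $m=\sum_{k\ge1}m_k$, where $m_k(\sigma)$ depends only on $\sigma_{-k},\dots,\sigma_k$. Assume that $\sum\|m_k\|_\infty<1$ and $\|m_k\|_\infty^{1/k}\to0$. Then there is a smooth $\mu$ with $|\mu|<1$ such that
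\begin{gather}\label{eq: mu bound}
\|\mu\|_{C^r}\le C^{r+1}r!^2\sum_{k\ge1}L^{kr}\|m_k\|_\infty,\qquad r\ge0,
\end{gather}
and, for $z$ near the origin,
\begin{gather}\label{eq: determinant}
d_{F_\mu}(z)=d_f(z)\prod_{n\ge1}\prod_{j\ge1}\big(Z_n(q^{-j}z)\,Z_n^*(q^{-j}z)\big)^j .
\end{gather}
\end{Thm}
\begin{proof}
Let $\rho_k=\delta L^{-k}/4$. Put $\tilde m_k(x)=m_k(\sigma)$ if $\dist(x,\iota\sigma)<2\rho_k$ for some $\sigma$, and $\tilde m_k(x)=0$ otherwise. This is consistent by Lemma \ref{lem: horseshoe}(b). Fix a nonnegative function of Gevrey order $2$ with integral $1$ and support in the unit disc. Rescale it to the disc of radius $\rho_k$, keeping the integral, and let $\mu_k$ be its convolution with $\tilde m_k$. Then
\begin{gather*}
\mu_k\circ\iota=m_k,\qquad |\mu_k|\le\|m_k\|_\infty,\qquad \|\mu_k\|_{C^r}\le C^{r+1}r!^2L^{kr}\|m_k\|_\infty .
\end{gather*}
So $\mu=\sum\mu_k$ is smooth, and it satisfies \eqref{eq: mu bound}, $|\mu|<1$ and $\mu\circ\iota=m$. It vanishes at all points whose distance from $\Omega$ is at least $\delta$.

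Since $DF_\mu$ is block triangular, Lemma \ref{lem: fibre} gives
\begin{gather*}
\tau_p(F_\mu)=\tau_p(f)+\sum_{n\ge1}\sum_{f^px=x}\frac{\alpha(x)^n+\overline{\alpha(x)}^{\,n}}{|\det(I-Df^p(x))|},\qquad\alpha(x)=\prod_{l=0}^{p-1}\mu(f^lx).
\end{gather*}
If $\alpha(x)\ne0$, then Lemma \ref{lem: horseshoe} shows that $x=\iota\sigma$ for a unique $\sigma$, and $S^p\sigma=\sigma$. The eigenvalues of $A_K$ are $q$ and $q^{-1}$, so at such a point
\begin{gather*}
\frac1{|\det(I-Df^p(x))|}=\frac{q^{-p}}{(1-q^{-p})^2}=\sum_{j\ge1}jq^{-jp}.
\end{gather*}
Substituting this into the definition of $d_{F_\mu}$ gives \eqref{eq: determinant}. All the series converge absolutely for small $|z|$, because $S^p$ has at most $3^p$ fixed points.
\end{proof}

We will use two kinds of functions $m$. Call an entry equal to $1$ a \emph{marker}. For $k\ge N$ let $W_k$ be the set of \emph{words} $\sigma_0\dots\sigma_{k-1}$, where $\sigma\in\Sigma$ has markers at $0$ and $k$ and none between them. Every concatenation of words belongs to $\Sigma$. Placing $0$ or $-1$ at the multiples of $N$, we see that
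\begin{gather}\label{eq: words}
2^{\lfloor k/N\rfloor-1}\le\#W_k\le3^k .
\end{gather}
Put $Q(w)=1-w-w^N$.

\begin{Cor}\label{cor: weights}
Let $0<\theta<1$, and let a number $\eps_\omega\in\Cm$ be given for every word $\omega$. Assume that $s_k=\max_{\omega\in W_k}|\eps_\omega|$ satisfies $\sum s_k<1-\theta$ and $s_k^{1/k}\to0$. Then \eqref{eq: determinant} holds for a suitable $\mu$ with either of the two choices
\begin{align}
\label{eq: renewal}
Z_n(w)&=Q(\theta^nw)\Big(1-\sum_{k\ge N}\theta^{n(k-1)}w^k\sum_{\omega\in W_k}\eps_\omega^n\Big),\\
\label{eq: diagonal}
Z_n(w)&=Q(\theta^nw)\prod_{k\ge N}\prod_{\omega\in W_k}\big(1-\eps_\omega^n\theta^{n(k-1)}w^k\big).
\end{align}
In both cases \eqref{eq: mu bound} holds with $\|m_1\|_\infty=\theta$, $\|m_k\|_\infty=s_k$ for $k\ge N$, and $m_k=0$ for other $k$.
\end{Cor}
\begin{proof}
Let $m_1(\sigma)=\theta$ if $\sigma_0\ne1$. For \eqref{eq: renewal}, let $m_k(\sigma)=\eps_\omega$ if $\sigma_0\dots\sigma_{k-1}=\omega\in W_k$ and $\sigma_k=1$. For \eqref{eq: diagonal}, require in addition that $\sigma_{-k}\dots\sigma_{-1}=\omega$. All other values are zero. Theorem \ref{thm: realization} applies, and it remains to compute $Z_n$.

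Consider all periodic concatenations of blocks from a given list, and assume that the decomposition into blocks is unique and the weight is multiplicative over blocks. Let $\rho(w)$ be the sum of $(\text{weight})\cdot w^{\text{length}}$ over the list. In the sum over $p$-periodic sequences with $l$ blocks per period, we may keep only the sequences in which a block starts at $0$ and replace $1/p$ by $1/l$. So these sequences contribute $\sum_l\rho(w)^l/l$ to $-\log Z_n$, that is, the factor $1-\rho(w)$ to $Z_n$.

Sequences without markers are built from the block $0$ and the block $(-1,0,\dots,0)$ of length $N$. They give $Q(\theta^nw)$. Periodic sequences with markers are built from words, and $\omega\in W_k$ has weight $(\eps_\omega\theta^{k-1})^n$. In the first case all concatenations count, which gives \eqref{eq: renewal}. In the second case only the repetitions of a single word can have nonzero weight, which gives \eqref{eq: diagonal}.
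\end{proof}

\section{Ideas of the proofs}
If only words of length at least $M$ are used in \eqref{eq: renewal}, then $d_{F_\mu}$ has a factor $1-z^Mg(z)$. Here $g$ can be any entire function such that $z^Mg$ is small enough on a disc of radius larger than $q$. This factor vanishes at the points $1/\lambda$, $\lambda\in\Lambda$, exactly when
\begin{gather}\label{eq: interpolation}
g(w)=w^{-M},\qquad w\in1/\Lambda .
\end{gather}
This is the discrete time form of the problem $g(\lambda)=\lambda e^{-i\sigma\lambda}$ in \cite{BG}, with $M$ in the role of the delay $\sigma$. In both problems the delay makes the data exponentially small. As in \cite{BG}, one can take an entire function $H$ that vanishes at the nodes and write the formal Lagrange series
\begin{gather*}
g(z)=H(z)\sum_{w\in1/\Lambda}\frac{w^{-M}}{H'(w)(z-w)} .
\end{gather*}
It need not converge, and in \cite{BG} its terms are collected in contour integrals around clusters of nodes. Our nodes lie outside a disc and there is no restriction on the growth of $g$, so a single contour is enough:
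\begin{gather}\label{eq: contour}
g(z)=\frac{H(z)}{2\pi i}\oint_{|w|=R_1}\frac{w^{-M}\,dw}{H(w)(w-z)},\qquad|z|<R_1 .
\end{gather}
It turns out that $1-z^Mg$ is the product of $H$ and a polynomial. Hence the determinant receives not only the zeros of $H$ but also its exponential factor. The resonances do not see this factor, and it produces the error in Theorem \ref{thm: error}. To keep the factors $Z_n$ with $n\ge2$ under control, we spread each Taylor coefficient of $z^Mg$ over several words.

For Theorem \ref{thm: ultra} each node gets its own word in \eqref{eq: diagonal}, which lets us use the exponential growth of $\#W_k$. Theorem \ref{thm: generic} rests on the same effect as \eqref{eq: interpolation}: an exponentially small change of long orbits becomes large far in the left half-plane.

\section{Prescribed zeros and prescribed error. Proofs of Theorems \ref{thm: sets} and \ref{thm: error}}

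\begin{Lem}\label{lem: interpolation}
Let $H$ be an entire function with $H(0)=1$ and no zeros in $\{|z|\le R_1\}$, and let $0<R<R_1$. For every $M\ge1$ there is a polynomial $P_M$ such that
\begin{gather*}
1-H(z)P_M(z)=\sum_{k\ge M}r_kz^k,
\end{gather*}
where the coefficients, which depend on $M$, satisfy $\sum_k|r_k|R^k\to0$ as $M\to\infty$.
\end{Lem}
\begin{proof}
Define $g$ by \eqref{eq: contour}. The identity
\begin{gather*}
\frac{z^M}{w^M(w-z)}=\frac1{w-z}-\sum_{k<M}\frac{z^k}{w^{k+1}}
\end{gather*}
and the Cauchy formula give $z^Mg=1-HP_M$, where $P_M$ is the Taylor polynomial of $1/H$ of order $M-1$. Fix $R_2\in(R,R_1)$. By \eqref{eq: contour} we have $|z^Mg(z)|\le C(R_2/R_1)^M$ for $|z|=R_2$, with $C$ independent of $M$. Hence $|r_k|\le C(R_2/R_1)^MR_2^{-k}$, and the claim follows.
\end{proof}

\begin{Lem}\label{lem: power sums}
For $c\in\Cm$ and $k\ge1$ there are $\eps_1,\dots,\eps_k\in\Cm$ such that $|\eps_l|\le|c|$, $\sum_l\eps_l=c$, and $\sum_l\eps_l^n=0$ for $2\le n\le k$.
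\end{Lem}
\begin{proof}
Define the numbers $\eps_l$ by $\prod_l(1-\eps_lw)=\sum_{l=0}^k(-cw)^l/l!$. The logarithm of this polynomial is $-cw+O(w^{k+1})$, which gives the power sums. By the Enestr\"om--Kakeya theorem, a polynomial whose coefficients are positive and nonincreasing has no zeros in the open unit disc. Applying this to $\sum_{l\le k}x^l/l!$, we get $|\eps_l|\le|c|$.
\end{proof}

\begin{Prop}\label{prop: main}
Let $1<q\le q_0$, and let $H$ be an entire function with $H(0)=1$ and no zeros in $\{|z|\le q\}$. Then there is a smooth $\mu$ with $|\mu|<1$ such that
\begin{gather}\label{eq: main}
d_{F_\mu}(z)=d_f(z)\prod_{\nu\in\mathcal N}(1-\nu z)\prod_{j\ge1}\big(H(q^{1-j}z)\,H^*(q^{1-j}z)\big)^j,\qquad z\in\Cm,
\end{gather}
where the multiset $\mathcal N$ satisfies $n_{\mathcal N}(t)=O(t^4)$.
\end{Prop}
\begin{proof}
Choose $R_1>q$ such that $H$ has no zeros in $\{|z|\le R_1\}$, and choose $\theta<1$ with $q/\theta<R_1$. Apply Lemma \ref{lem: interpolation} with $R=q/\theta$ and put $c_k=\theta(q/\theta)^kr_k$. By that lemma and \eqref{eq: words}, we can take $M\ge N$ so large that
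\begin{gather*}
\sum_{k\ge M}|c_k|<\min(\theta,1-\theta),\qquad\#W_k\ge k\quad\text{for }k\ge M .
\end{gather*}
Also $|c_k|^{1/k}\to0$, since $HP_M$ is entire. For each $k\ge M$ pick $k$ words in $W_k$ and assign to them the numbers given by Lemma \ref{lem: power sums} for $c=c_k$. Assign zero to all other words, and apply Corollary \ref{cor: weights} in the form \eqref{eq: renewal}.

For $n=1$ we get
\begin{gather*}
Z_1(w)=Q(\theta w)\Big(1-\sum_{k\ge M}r_k(qw)^k\Big)=H(qw)\,p_1(w),\qquad p_1(w)=Q(\theta w)P_M(qw).
\end{gather*}
For $n\ge2$ the terms with $k\ge n$ in \eqref{eq: renewal} vanish, so $p_n=Z_n$ is a polynomial of degree at most $N+n$. The coefficient of $w^k$ in its second factor is at most $k\theta^{nk}$ in modulus. Since $\sum_{k\ge1}k4^{-k}<1$ and $4^{-1}+4^{-N}<1$, the polynomial $p_n$ has no zeros in $\{|w|\le\theta^{-n}/4\}$.

Thus for every $n\ge1$ we have $p_n(0)=1$, $\deg p_n\le Cn$, and the reciprocals of the zeros of $p_n$ are at most $C\theta^n$ in modulus. Let $\mathcal N$ consist of the reciprocals of the zeros of $(p_n(q^{-j}z)p_n^*(q^{-j}z))^j$ for all $n,j\ge1$. Only the pairs with $n,j\le Ct$ contribute to $n_{\mathcal N}(t)$ for $t\ge1$, and each of them contributes at most $Cnj$ points. Hence $n_{\mathcal N}(t)=O(t^4)$, and in particular $\sum|\nu|<\infty$. The last product in \eqref{eq: main} converges locally uniformly, because $H(q^{1-j}z)=1+O(q^{-j})$ on compact sets. Now \eqref{eq: determinant} gives \eqref{eq: main} near the origin, and both sides are entire.
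\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sets}]
The points $1/\lambda$ have no finite accumulation point and lie outside the closed unit disc. So they lie outside $\{|z|\le q\}$ for some $q\in(1,q_0]$. By the Weierstrass theorem there is an entire $H$ with $H(0)=1$ whose zeros, with multiplicities, are exactly these points. By \eqref{eq: main} the quotient $d_{F_\mu}/H$ is entire, so $\Lambda\subset\Res(F_\mu)$. The map $F_\mu$ has the required properties by Lemma \ref{lem: Anosov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: error}]
Take $q=q_0$, so that $f$ is linear and $d_f(z)=1-z$. Apply Proposition \ref{prop: main} to the entire function without zeros
\begin{gather*}
H(z)=H^*(z)=\exp\Big(-\frac12\sum_{p\ge1}(1-q^{-p})^2\,\frac{e_p}p\,z^p\Big).
\end{gather*}
Since $\sum_{j\ge1}jq^{(1-j)p}=(1-q^{-p})^{-2}$, the map $F=F_\mu$ satisfies
\begin{gather*}
d_F(z)=\exp\Big(-\sum_{p\ge1}\frac{e_p}pz^p\Big)\,(1-z)\prod_{\nu\in\mathcal N}(1-\nu z).
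\end{gather*}
Therefore $\Res(F)=\{1\}\cup\mathcal N$. Comparing the Taylor coefficients of the logarithms, we obtain \eqref{eq: error}.

Consider the suspension, and let $\varphi\in C_c^\infty(a,\infty)$ with $a>0$. Two integrations by parts give
\begin{gather*}
\Big|\int\varphi(t)e^{st}dt\Big|\le\frac{Ce^{a\Re s}}{(1+|s|)^2},\qquad\Re s\le0 .
\end{gather*}
The sum of these bounds over $s=\log\lambda+2\pi ik$ is at most $C\sum_\lambda|\lambda|^a$, which is finite because $n_{\Res(F)}(t)=O(t^4)$. By the Poisson summation formula in $k$, the left-hand side of \eqref{eq: TF} paired with $\varphi$ equals $\sum_p\varphi(p)\sum_\lambda\lambda^p$. The right-hand side gives $\sum_p\varphi(p)\tau_p(F)$, so the difference is $\sum_pe_p\varphi(p)$.
\end{proof}

\section{Ultradifferentiable maps. Proof of Theorem \ref{thm: ultra}}
Enumerate $\Lambda=\{\lambda_1,\lambda_2,\dots\}$ so that the numbers $t_i=-\log|\lambda_i|$ do not decrease. Choose $q\in(1,q_0]$ and $\theta<1$ with $q|\lambda_1|<\theta$. For an integer $k_0\ge N$ put
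\begin{gather*}
k_i=k_0+N\lceil\log_2i\rceil,\qquad i\ge1 .
\end{gather*}
The value $k_0+Nl$ is taken at most $2^l$ times, so by \eqref{eq: words} there are distinct words $\omega_i\in W_{k_i}$. Set
\begin{gather*}
\eps_{\omega_i}=\theta\,(q\lambda_i/\theta)^{k_i},
\end{gather*}
and assign zero to all other words. Then $\sum s_k\le\sum_{k\ge k_0}(q|\lambda_1|/\theta)^k<1-\theta$ if $k_0$ is large.

For large $i$ we have $i\le n_\Lambda(t_i)\le\exp(Ct_i^{\upsilon-1})$, hence $t_i\ge c\,k_i^{1/(\upsilon-1)}$. Since $|\eps_{\omega_i}|\le(q/\theta)^{k_i}e^{-t_ik_i}$, this gives, with a smaller $c>0$,
\begin{gather}\label{eq: decay}
s_k\le C\exp\big(-c\,k^{\upsilon/(\upsilon-1)}\big).
\end{gather}
So Corollary \ref{cor: weights} applies in the form \eqref{eq: diagonal}. For every $R>0$ we have
\begin{gather*}
\sum_{n,j\ge1}\sum_{k\ge N}\sum_{\omega\in W_k}j\,|\eps_\omega|^n\theta^{n(k-1)}q^{-jk}R^k\le\sum_{n\ge1}\theta^n\sum_{j\ge1}jq^{-j}\sum_{k\ge N}(3R)^ks_k<\infty .
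\end{gather*}
Hence \eqref{eq: determinant} represents $d_{F_\mu}/d_f$ as a product of polynomials that converges locally uniformly in $\Cm$. The factor with $n=j=1$ and $\omega=\omega_i$ equals $1-(\lambda_iz)^{k_i}$. Therefore $\Lambda\subset\Res(F_\mu)$, with multiplicities.

By Young's inequality, $kr\log L\le\frac c2k^{\upsilon/(\upsilon-1)}+Cr^\upsilon$. Together with \eqref{eq: mu bound} and \eqref{eq: decay}, this shows that $\mu\in\U^\upsilon$. The class $\U^\upsilon$ is closed under composition. Indeed, the Fa\`a di Bruno formula for a derivative of order $r$ has at most $(Cr)^r$ terms, and $r_1^\upsilon+\dots+r_l^\upsilon\le r^\upsilon$ whenever $r_1+\dots+r_l=r$. The function $h$ is Gevrey and $\beta_a(y)$ is real-analytic in $(a,y)$. So $F_\mu$ and its explicit inverse belong to $\U^\upsilon$. The suspension of $F_\mu$ is then of class $\U^\upsilon$ in its natural atlas.

Finally, take $\upsilon=2$, any $T>0$, and $\Lambda=\{i^{-1/T}\colon i\ge2\}$. Then $n_\Lambda(t)\le e^{Tt}$, and the suspension has resonances at the points $-T^{-1}\log i$. For every nonzero $\varphi\ge0$ supported in $(0,T)$ we have $\sum_i\int\varphi(t)\,i^{-t/T}dt=\infty$. Thus the series in \eqref{eq: TF} does not converge absolutely. \qed

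\section{Generic time changes. Proof of Theorem \ref{thm: generic}}
We use the following standard properties of Anosov flows, see \cite{FH}. Smooth time changes of an Anosov flow are Anosov. For $T\ge1$ there are at most $e^{CT}$ closed orbits of period at most $T$, and
\begin{gather*}
c\le|\det(I-P_\gamma)|\le e^{CT_\gamma}.
\end{gather*}
If the flow is transitive, then every ball of radius $\rho<1/2$ meets a closed orbit of period at most $C\log(1/\rho)$. To obtain it, close up a long orbit segment centred at the centre of the ball by a segment of bounded length. The closed orbit given by the shadowing lemma is exponentially close to the middle of the long segment.

The first lemma shows that \eqref{eq: TF} restricts the growth of the determinant. The second shows that generically there is no such restriction.

\begin{Lem}\label{lem: growth}
If \eqref{eq: TF} holds, then $\log|D_X(s)|\le Ce^{C|s|}$ for all $s\in\Cm$.
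\end{Lem}
\begin{proof}
Enumerate $\Res(X)=\{s_j\}$ and let $T_0$ be the shortest period. Take a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,T_0/3]$ and $\chi=1$ on $[2T_0/3,\infty)$. Put
\begin{gather*}
Y(s)=\int\chi'(t)e^{-st}dt,
\end{gather*}
so that $Y(0)=1$. On the Fr\'echet space of smooth functions supported in $[T_0/3,2T_0/3]$, the seminorm $\varphi\mapsto\sum_j|\int\varphi(t)e^{s_jt}dt|$ is finite and lower semicontinuous. By the Baire theorem it is continuous. Applying it to $\chi'(t)e^{-st}$, we get $\sum_j|Y(s-s_j)|\le Ce^{C|s|}$. The mean value inequality improves this to
\begin{gather}\label{eq: sum}
\sum_j\sup_{|\zeta-s|\le1}|Y(\zeta-s_j)|\le Ce^{C|s|}.
\end{gather}
In particular, the number of $s_j$ with $|s_j|\le R+1$ is at most $Ce^{CR}$.

Fix $s_0>0$ such that \eqref{eq: D} converges absolutely for $\Re s\ge s_0-1$. Then $\Re s_j<s_0-1$ for all $j$. For $\Re s\ge s_0$, pair \eqref{eq: TF} with $(\chi(t)-\chi(t-\ell))e^{-st}$, where $\ell>0$. The left-hand side gives
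\begin{gather*}
\sum_j\frac{Y(s-s_j)}{s-s_j}\big(1-e^{-(s-s_j)\ell}\big).
\end{gather*}
Letting $\ell\to\infty$ on both sides, we obtain
\begin{gather*}
\frac{D_X'(s)}{D_X(s)}=\sum_j\frac{Y(s-s_j)}{s-s_j}.
\end{gather*}
By \eqref{eq: sum} the series defines a meromorphic function, so this identity holds in the whole plane. For $R\ge s_0$ let $\Pi(s)=\prod_{|s_j|\le R+1}(s-s_j)$. In the disc $\{|s|\le R\}$ the logarithmic derivative of $D_X/\Pi$ equals
\begin{gather*}
\sum_{|s_j|\le R+1}\frac{Y(s-s_j)-1}{s-s_j}+\sum_{|s_j|>R+1}\frac{Y(s-s_j)}{s-s_j}.
\end{gather*}
This is $O(e^{CR})$, since $(Y(\zeta)-1)/\zeta$ is an entire function of exponential type. In the same disc $\log|\Pi(s)/\Pi(s_0)|\le Ce^{CR}\log(2R+1)$, because $|s_0-s_j|\ge1$. Integration from $s_0$ to $s$ gives the required bound.
\end{proof}

\begin{Lem}\label{lem: Baire}
Let $X$ be as in Theorem \ref{thm: generic}, write $D_\phi=D_{e^{-\phi}X}$, and let $\Psi>0$ be a continuous increasing function on $[0,\infty)$. Then the set
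\begin{gather*}
E_\Psi=\{\phi\in C^\infty(\mathcal M,\R)\colon|D_\phi(s)|\le\Psi(|s|)\text{ for all }s\in\Cm\}
\end{gather*}
is closed and has empty interior.
\end{Lem}
\begin{proof}
A time change preserves the closed orbits, the ratios $T_\gamma^\#/T_\gamma$ and the numbers $\det(I-P_\gamma)$. Hence
\begin{gather*}
\log D_\phi(s)=-\sum_\gamma w_\gamma e^{-sT_\gamma(\phi)},\qquad T_\gamma(\phi)=\int_\gamma e^\phi\,dt,
\end{gather*}
with weights $w_\gamma>0$ that do not depend on $\phi$. If $\phi_i\in E_\Psi$ and $\phi_i\to\phi$, then $D_{\phi_i}\to D_\phi$ for large $\Re s$ by dominated convergence. By Vitali's theorem the convergence holds everywhere, so $E_\Psi$ is closed.

Suppose that $E_\Psi$ has an interior point. After a time change we may assume that it contains $\{\|\phi\|_{C^r}\le\eps\}$ for some $r$ and $\eps>0$. Fix $s_0>0$ such that the series for $\log D_0(s_0)$ converges. Below, $T$ is large and the constants do not depend on it.

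The closed orbits of period at most $T$ have total length at most $e^{C_1T}$. Put $\rho=e^{-C_1T}$. Since $\dim\mathcal M\ge3$, the $\rho$-neighbourhood of these orbits has volume $O(\rho)$. So some ball $B(x,\rho)$ avoids all of them. Choose $\phi\ge0$ supported in this ball, with $\|\phi\|_{C^r}\le\eps$ and $\phi\ge c\rho^r$ on $B(x,\rho/2)$. Then $\phi\in E_\Psi$, the inequality $T_\gamma(\phi)\ge T_\gamma$ holds for all $\gamma$, and it is an equality when $T_\gamma\le T$.

Some primitive closed orbit $\gamma_0$ of period at most $CT$ meets $B(x,\rho/4)$. It satisfies $T_{\gamma_0}(\phi)-T_{\gamma_0}\ge c\rho^{r+1}$ and $w_{\gamma_0}\ge e^{-CT}$. All terms of the series
\begin{gather*}
\log D_\phi(s_0)-\log D_0(s_0)=\sum_\gamma w_\gamma\big(e^{-s_0T_\gamma}-e^{-s_0T_\gamma(\phi)}\big)
\end{gather*}
are nonnegative. Keeping only $\gamma_0$, we see that the entire function $u=D_\phi-D_0$ satisfies
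\begin{gather}\label{eq: lower}
u(s_0)\ge e^{-C_2T}.
\end{gather}

On the other hand, only the orbits with $T_\gamma>T$ contribute to $\log D_\phi-\log D_0$, and both logarithms are uniformly bounded for $\Re s\ge s_0$. Therefore
\begin{gather*}
|u(s)|\le Ce^{-T(\Re s-s_0)},\qquad\Re s\ge s_0 .
\end{gather*}
We also have $|u(s)|\le2\Psi(|s|)$ everywhere. Average $\log|u|$ over the circle $|s-s_0|=R$, using the first bound on its right half and the second on its left half. This gives
\begin{gather*}
\log|u(s_0)|\le-\frac{RT}\pi+C_R,
\end{gather*}
where $C_R$ does not depend on $T$. For a fixed $R>\pi C_2$ and large $T$ this contradicts \eqref{eq: lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: generic}]
Put $\Psi_l(t)=l\exp(e^{t^2})$ for integers $l\ge1$. By Lemma \ref{lem: growth}, every $\phi$ for which the flow of $e^{-\phi}X$ satisfies \eqref{eq: TF} belongs to some $E_{\Psi_l}$. By Lemma \ref{lem: Baire}, the union of these sets is meagre in $C^\infty(\mathcal M,\R)$.
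\end{proof}

\end{document}
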